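\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{thm}[Lemma]{Theorem}
\newtheorem{cor}[Lemma]{Corollary}
\newtheorem{prop}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[Lemma]{Example}

\title[Cuspidal curves and the Miyaoka--Yau inequality]{Cuspidal curves and the Miyaoka--Yau inequality in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a smooth projective curve over an algebraically closed field of characteristic $p>0$. A cuspidal model of $C$ is an injective morphism $C\to\PP^2$. In characteristic zero such morphisms are controlled by the logarithmic Miyaoka--Yau inequality. In characteristic $p$ that inequality fails, whatever constant is used.

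In this article we prove that it holds for every smooth surface, open or complete, with constant $(p+1)^2/p$, after a purely inseparable modification. It follows that surfaces with bounded Euler characteristic and boundedly many ends are, up to such modifications, either birationally bounded or not of log general type. We deduce that a natural topological condition, necessary for the existence of a cuspidal model, is constructible on $M_g$. We also show that in every positive characteristic the generic curve of genus $g\geq4$ has no pluricanonical cuspidal model. We do not decide whether there is a curve with no cuspidal model at all.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cuspidal curves}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $C$ be a smooth connected projective curve over $k$. A \emph{cuspidal model} of $C$ is a morphism $\varphi:C\to\PP^2$ which is injective on points. Its image has only unibranch singularities. Smooth plane curves have cuspidal models. So do hyperelliptic curves: take an equation $y^2+h(x)y=f(x)$ with a ramification point at infinity.

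It is an old question whether every curve has one; see \cite{Piene,Gorlach}. The question has a particular interest in characteristic $p$, where Ferrand \cite{Ferrand} proved that a smooth space curve with a cuspidal plane projection is a set-theoretic complete intersection. Piene \cite{Piene} showed that a general canonical curve of genus $4$ has no such projection. The difficulty in the general question is that the degree of $\varphi$ is unbounded. This is most serious over $\Fb$, where countably many proper subvarieties of the moduli space $M_g$ can contain all of its closed points.

\subsection{The Miyaoka--Yau inequality}
A \emph{log surface} is a pair $(X,D)$, where $X$ is a smooth connected projective surface and $D$ is a reduced simple normal crossings divisor, possibly zero. Its \emph{volume} is
\[\vol(X,D)=\limsup_{m\to\infty}\frac{2h^0(m(K_X+D))}{m^2}.\]
We write $b_i$ and $e$ for $\ell$-adic Betti numbers and Euler characteristics, where $\ell\neq p$. If $D$ has $n$ irreducible components, we set
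\begin{equation}\label{eps}
\eps(X,D):=e(X\setminus D)+b_0(D)=e(X)-n+b_1(D).
\end{equation}
Thus $\eps$ is the Euler characteristic of the open surface plus its number of ends, and $\eps(X,0)=c_2(X)$.

Over $\mathbb C$, the logarithmic Miyaoka--Yau inequality \cite{Miyaoka,KNS} implies that $\vol\leq3\eps$ whenever the volume is positive. It is the main source of restrictions on cuspidal curves which do not depend on the degree; see for example \cite{Tono}. In characteristic $p$, Szpiro \cite{Szpiro} showed that no function of $c_2$ bounds $c_1^2$ for minimal surfaces of general type. Here is a logarithmic example of the same kind.

\begin{eg}\label{graph}
Let $C$ be a curve of genus $g\geq2$ defined over $\F_p$. Let $X=C\times C$, and let $D_q$ be the graph of the $q$-power Frobenius endomorphism of $C$. Then
\[\vol(X,D_q)=8(g-1)^2+(2g-2)(q+2),\]
while $\eps(X,D_q)=4(g-1)^2+2g-1$ does not depend on $q$.
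\end{eg}

Langer \cite{LangerLog} proved logarithmic Miyaoka--Yau inequalities under the hypothesis that the pair lifts modulo $p^2$. Gu, Sun and Zhou \cite{GSZ} proved that $K_X^2\leq32\chi(\OO_X)$ for all minimal surfaces of general type, but this gives no upper bound for $K_X^2$ in terms of $c_2$. We impose no hypothesis on the surface. Instead we allow it to be changed in a way which is almost invisible to the \'etale topology.

\begin{Def}
An \emph{inseparable model} of $(X,D)$ is a log surface $(X',D')$ with a surjective morphism $\psi:X'\to X$ satisfying the following conditions.
\begin{itemize}
\item The extension $k(X')/k(X)$ is purely inseparable.
\item There is a finite set $\Sigma\subset X\setminus D$ such that $D'=\psi^{-1}(D\cup\Sigma)$ as sets, and $\psi$ is finite over $X\setminus(D\cup\Sigma)$.
\end{itemize}
\end{Def}

The map $X'\setminus D'\to X\setminus(D\cup\Sigma)$ is then a universal homeomorphism, and all fibres of $\psi$ are connected. Hence $\eps(X',D')=\eps(X,D)$. An inseparable model of an inseparable model is again one. In Example \ref{graph}, the pair $(X,D_1)$ is an inseparable model of every $(X,D_q)$.

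\subsection{Statement of results}
Our first result concerns the cuspidal models which come from canonical curves and their Veronese re-embeddings. By a \emph{generic} curve we mean one whose moduli point lies over the generic point of $M_{g,\F_p}$.

\begin{thm}\label{canonical}
Let $C$ be a generic curve of genus $g\geq4$. Then $C$ has no cuspidal model $\varphi$ for which $\varphi^*\OO(1)$ is a multiple of $K_C$ in $\operatorname{Pic}(C)\otimes\Q$.
\end{thm}

\begin{cor}\label{projection}
Let $g\geq4$ and $m\geq1$. Over any algebraically closed field of characteristic $p$, including $\Fb$, a general $m$-canonical curve of genus $g$ has no injective projection to $\PP^2$ from a centre disjoint from the curve.
\end{cor}

To treat arbitrary cuspidal models we prove the following inequality, which is our main result.

\begin{thm}\label{main}
Every log surface $(X,D)$ in characteristic $p$ has an inseparable model $(X',D')$ with
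\[\vol(X',D')\leq\frac{(p+1)^2}{p}\,\max\{\eps(X,D),0\}.\]
\end{thm}

In particular, a smooth projective surface $X$ with $c_2(X)\geq0$ has a generically purely inseparable smooth cover $X'$ with $\vol(K_{X'})\leq(p+2+\frac1p)c_2(X)$. So all failures of the Miyaoka--Yau inequality beyond this constant are caused by inseparability.

\begin{thm}\label{bounded}
Fix $p$ and an integer $c$. There are finitely many log smooth projective families of log surfaces, over irreducible $\Fb$-varieties, with the following property. For any $k$, every log surface over $k$ with $\eps\leq c$ has an inseparable model $(X',D')$ such that either
\begin{enumerate}
\item[(i)] $\vol(X',D')=0$, or
\item[(ii)] there are a fibre $(Z,B)$ of one of the families and a birational morphism $X'\to Z$ which maps each component of $D'$ to a point or onto a component of $B$.
\end{enumerate}
\end{thm}

Say that a curve $C$ of genus $g$ is \emph{homologically cuspidal} if it is a component of $D$ for some log surface $(X,D)$ with
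\begin{equation}\label{hom}
b_1(X\setminus D)=0,\qquad b_2(X\setminus D)=2g.
\end{equation}
We shall see that a curve with a cuspidal model is homologically cuspidal. The definition bounds neither the degree nor the Picard number of $X$. Nevertheless:

\begin{thm}\label{constructible}
Let $g\geq3$. There is a constructible subset $Q_g\subseteq M_{g,\F_p}$ such that, for every $k$, a curve of genus $g$ over $k$ is homologically cuspidal if and only if its moduli point lies in $Q_g$.
\end{thm}

Consequently, if the curves over $\Fb$ with a cuspidal model are Zariski dense in $M_g$, then the generic curve is homologically cuspidal. We have not been able to decide whether the generic curve of large genus has this property. Our results therefore fall short of answering the question of Section 1.1 for arbitrary polarisations.

\subsection{Structure of paper}
Section 2 proves Theorem \ref{canonical} and its corollary, and is independent of the rest. In Section 3 we show that a log surface of large volume has a very positive invertible sheaf of logarithmic $1$-forms. In Section 4 we divide by the corresponding foliation and prove Theorem \ref{main}. Theorems \ref{bounded} and \ref{constructible} are proved in Section 5.

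The passage from instability to $p$-closed foliations goes back to work of Miyaoka, Ekedahl \cite{Ekedahl} and Shepherd-Barron \cite{SB}. Modifying a bundle along the negative part of a Zariski decomposition is an idea of Miyaoka \cite{Miyaoka}. Our contribution is to show that the quotient decreases the volume by a fixed factor while leaving $\eps$ unchanged, so that the construction can be repeated.

\section{The separating variety of a plane model}

For a nonconstant morphism $\varphi:C\to\PP^2$, let
\[\mathcal S_\varphi=C\times_{\PP^2}C\subseteq C\times C\]
be the scheme of pairs of points which $\varphi$ does not separate. Then $\varphi$ is injective if and only if $\mathcal S_\varphi$ is supported on the image of the diagonal $\delta:C\to C\times C$.

\begin{Lemma}\label{cycle}
Let $\varphi$ be a cuspidal model and let $H=\varphi^*\OO(1)$. Then
\[H\times H=(\deg H)\,\delta_*H\quad\text{in }\CH_0(C\times C).\]
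\end{Lemma}

\begin{proof}
The diagonal of $\PP^2\times\PP^2$ has class $h_1^2+h_1h_2+h_2^2$, which pulls back to $H\times H$. By the refined intersection product \cite[Chapter 6]{Fulton}, this pull-back comes from $\CH_0(\mathcal S_\varphi)$. So it equals $\delta_*z$ for some $z\in\CH_0(C)$. Projecting to the first factor gives $z=(\deg H)H$.
\end{proof}

We use the following theorem of Yin \cite{Yin}, which extends a result of Green and Griffiths to every characteristic. For the generic curve of genus $g\geq4$, the Faber--Pandharipande cycle
\[K_C\times K_C-(2g-2)\delta_*K_C\]
is nonzero in $\CH_0(C\times C)\otimes\Q$. It remains nonzero after any extension of the ground field, since base change is injective on rational Chow groups.

\begin{proof}[Proof of Theorem \ref{canonical} and Corollary \ref{projection}]
Suppose $H=\lambda K_C$ with $\lambda\in\Q$. Then $\lambda\neq0$, and Lemma \ref{cycle} says that $\lambda^2$ times the Faber--Pandharipande cycle vanishes. This proves the theorem.

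For fixed $m$, curves together with three sections of $mK_C$ are parametrised by a scheme of finite type. It is a constructible condition that the sections define an injective morphism. By Chevalley's theorem, the curves which admit such sections form a constructible subset of $M_{g,\F_p}$. This subset misses the generic point, so it is nowhere dense.
\end{proof}

\section{Positive sheaves of logarithmic forms}

Throughout this section $(X,D)$ is a log surface whose volume $v$ satisfies
\begin{equation}\label{large}
v>0,\qquad v>\frac{(p+1)^2}{p}\,\eps(X,D).
\end{equation}

We use the minimal model program for surface pairs and the connectedness theorem, both of which hold in every characteristic \cite{Tanaka}. Running the $(K_X+D)$-program gives a birational morphism $f:X\to S$. With $B=f_*D$, the pair $(S,B)$ is divisorially log terminal and $K_S+B$ is nef. We write $P$ for the pull-back of $K_S+B$ to any resolution of $S$. Then
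\[v=P^2=(K_X+D)\cdot P.\]

Our goal is the following.

\begin{prop}\label{subsheaf}
There is a saturated invertible subsheaf $L\subset\Omega^1_X(\log D)$ with $L\cdot P>\frac{p}{p+1}v$.
\end{prop}

We first pass to a more convenient surface. Let $Z\to S$ be the minimal resolution. Let $\Delta$ be the sum of the strict transform of $B$ and all the exceptional curves. The singularities of $S$ are rational, and are described as follows \cite[Section 3.3]{Kollar}.
\begin{itemize}
\item Over a singular point on $B$ lies a chain $E_1,\dots,E_r$ of smooth rational curves. The strict transform of $B$ meets it once, transversally, on $E_r$.
\item Over a singular point off $B$ lies a tree of smooth rational curves, which is a chain or a star with three branches.
\end{itemize}
Thus $(Z,\Delta)$ is a log surface, and
\[K_Z+\Delta=P+N_1+N_2,\]
where $N_1$ and $N_2$ are supported on the exceptional curves of the first and second kind respectively. Their coefficients lie in $(0,1]$, because the resolution is minimal.

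\begin{Lemma}\label{euler}
We have $4e(Z\setminus\Delta)-N_2^2\leq4\eps(X,D)$.
\end{Lemma}

\begin{proof}
Consider one step $(S_i,B_i)\to(S_{i+1},B_{i+1})$ of the program. It contracts a curve $E$, and $E\cong\PP^1$ because the singularities are rational. We claim that $e(S_i\setminus B_i)+b_0(B_i)$ does not increase.

If $E\not\subset B_i$, then $E\cap B_i$ has at most one point by the connectedness theorem. So the first term drops by one and the second is unchanged. If $E$ is a connected component of $B_i$, the first term rises by one and the second drops by one. In the remaining case neither changes. This proves the claim.

Let $t$ be the number of singular points of $S$ off $B$. By the claim,
\[e(Z\setminus\Delta)+t=e(S\setminus B)\leq\eps(X,D).\]
Write $N_2=\sum a_iE_i$, and let $\beta_i$ be the number of neighbours of $E_i$ in $\Delta$. By adjunction,
\[-N_2^2=-N_2\cdot(K_Z+\Delta)=\sum a_i(2-\beta_i)\leq3t.\]
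The two inequalities give the result.
\end{proof}

Set $\EE=\Omega^1_Z(\log\Delta)$, so that $c_1(\EE)=K_Z+\Delta$ and $c_2(\EE)=e(Z\setminus\Delta)$. We have no bound for $-N_1^2$ in terms of $\eps$. The next lemma will let us remove $N_1$ from $c_1$ without changing $c_2$.

\begin{Lemma}\label{chain}
On a neighbourhood of each chain of the first kind, $\EE$ has a nowhere vanishing section.
\end{Lemma}

\begin{proof}
Let $E_{r+1}$ be the component of the strict transform of $B$ which meets $E_r$. Define integers by
\[m_0=0,\qquad m_1=1,\qquad m_{i+1}=-E_i^2\,m_i-m_{i-1}\quad(1\leq i\leq r).\]
Consecutive terms are coprime. The divisor $\sum_{i=1}^{r+1}m_iE_i$ has degree zero on $E_1,\dots,E_r$. Since the singularity is rational, it is the divisor of a rational function $u$ on a neighbourhood of the chain \cite[Theorem 12.1]{Lipman}.

Put $\omega=du/u$, and let $1\leq i\leq r$. If $p\nmid m_i$, then the residue of $\omega$ along $E_i$ is a nonzero constant, so $\omega$ has no zero on $E_i$.

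If $p\mid m_i$, then $i\geq2$ and $p\nmid m_{i\pm1}$. In this case $\omega|_{E_i}$ is a section of the subbundle
\[\Omega^1_{E_i}\bigl(\log(E_{i-1}+E_{i+1})|_{E_i}\bigr)\cong\OO_{E_i}\]
of $\EE|_{E_i}$. It has nonzero residues at the two nodes, so again it has no zero.
\end{proof}

Let $F$ denote the absolute Frobenius morphism. We recall Shepherd-Barron's form of Bogomolov's theorem \cite[Theorem 1]{SB}.

\begin{prop}\label{SB}
Let $\mathcal G$ be a bundle of rank two on a smooth projective surface, and suppose that $\operatorname{disc}(\mathcal G):=c_1(\mathcal G)^2-4c_2(\mathcal G)$ is positive. Then for some $j\geq0$ there is an exact sequence
\[0\to A\to F^{j*}\mathcal G\to I\otimes A'\to0,\]
where $A$ and $A'$ are invertible, $I$ is the ideal of a finite subscheme, and $A-A'$ has positive degree on ample divisors. In particular $(A-A')^2\geq p^{2j}\operatorname{disc}(\mathcal G)$.
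\end{prop}

For an invertible subsheaf $A\subset F^{j*}\EE$, define its slope by
\[s(A)=\frac{A\cdot P}{p^jv}.\]

\begin{Lemma}\label{pullback}
Some $F^{j*}\EE$ has an invertible subsheaf of slope greater than $\frac p{p+1}$.
\end{Lemma}

\begin{proof}
Let $q=p^a$ and $W=\lfloor qN_1\rfloor$. Exterior product with the Frobenius pull-backs of the sections in Lemma \ref{chain} gives a surjection
\[F^{a*}\EE\longrightarrow(\det F^{a*}\EE)|_W.\]
Its kernel $\EE_q$ is locally free of rank two. Writing $c_i=c_i(\EE)$, its total Chern class is
\[(1+qc_1+q^2c_2)\,\frac{1+qc_1-W}{1+qc_1}=1+(qc_1-W)+q^2c_2.\]
Now $qc_1-W=q(P+N_2)+(qN_1-W)$. The last term has bounded coefficients and is orthogonal to $P$ and $N_2$. By Lemma \ref{euler} and \eqref{large},
\[\lim_{q\to\infty}\frac{\operatorname{disc}(\EE_q)}{q^2}=v+N_2^2-4c_2\geq v-4\eps(X,D)>\Bigl(\frac{p-1}{p+1}\Bigr)^2v.\]

Fix $q$ so large that $\operatorname{disc}(\EE_q)/q^2$ exceeds the right-hand side, and apply Proposition \ref{SB} to $\EE_q$. The Hodge index theorem gives
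\[(A-A')\cdot P\geq\sqrt{(A-A')^2\,P^2}>p^jq\,\frac{p-1}{p+1}\,v.\]
On the other hand $(A+A')\cdot P=p^jqv$. Hence $A\cdot P>p^jq\frac p{p+1}v$. As Frobenius is flat on $Z$, the sheaf $A$ is a subsheaf of $F^{(j+a)*}\EE$.
\end{proof}

It remains to remove the Frobenius pull-back. We use the standard argument with the canonical connection, as in \cite{LangerSS}.

\begin{proof}[Proof of Proposition \ref{subsheaf}]
Take $j$ minimal in Lemma \ref{pullback}, and let $A\subset F^{j*}\EE$ have slope $s>\frac p{p+1}$. Since $P$ is nef, we may assume that $A$ is saturated.

Suppose that $j\geq1$. If the canonical connection preserved $A$, then by Cartier descent \cite[Theorem 5.1]{Katz} the sheaf $A$ would be the pull-back of an invertible subsheaf of $F^{(j-1)*}\EE$. That subsheaf would have the same slope, contradicting minimality.

So the second fundamental form $A\to(F^{j*}\EE/A)\otimes\Omega^1_Z$ is nonzero. It gives an inclusion
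\[A^{\otimes2}\otimes(\det\EE)^{-p^j}\hookrightarrow\Omega^1_Z\subseteq\EE.\]
This subsheaf of $\EE$ has slope
\[p^j(2s-1)>\frac{p(p-1)}{p+1}\geq\frac p{p+1},\]
which again contradicts minimality. Therefore $j=0$.

Let $L$ be the saturated subsheaf of $\Omega^1_X(\log D)$ with the same generic fibre as $A$. It is reflexive of rank one, hence invertible. The pairs $(X,D)$ and $(Z,\Delta)$ agree over the complement of a finite subset of $S$. So $L$ and the pull-back of $A$ differ by an $f$-exceptional divisor, and $L\cdot P=A\cdot P$.
\end{proof}

\section{Smaller inseparable models}

We recall the basic facts about quotients by foliations \cite{RS,Ekedahl}. Let $\FF\subset T_X$ be a saturated invertible subsheaf which is closed under $p$th powers. The functions killed by $\FF$ define a normal projective surface $Y$ and a factorisation
\[X\xrightarrow{\ \pi\ }Y\longrightarrow X^{(p)}\]
of the relative Frobenius morphism, with $\deg\pi=p$. The surface $Y$ is $\Q$-factorial, and
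\begin{equation}\label{RS}
K_X\sim\pi^*K_Y+(p-1)c_1(\FF).
\end{equation}
For an irreducible curve $E\subset X$ with reduced image $\pi(E)$, we have $\pi^*\pi(E)=E$ if $\FF$ is tangent to $E$, and $\pi^*\pi(E)=pE$ otherwise.

\begin{prop}\label{step}
Suppose that $(X,D)$ satisfies \eqref{large}. Then it has an inseparable model $(X_1,D_1)$ with
\[\vol(X_1,D_1)<\frac{4p}{(p+1)^2}\,\vol(X,D).\]
\end{prop}

\begin{proof}
Keep the notation of Section 3, and put $G=K_X+D-L$. By Proposition \ref{subsheaf},
\begin{equation}\label{G}
G\cdot P<\frac v{p+1},\qquad(pG-L)\cdot P<0.
\end{equation}
The annihilator $\FF_0\subset T_X(-\log D)$ of $L$ is isomorphic to $\OO(-G)$, and the quotient $T_X(-\log D)/\FF_0$ embeds in $L^{-1}$.

The sheaf $T_X(-\log D)$ is closed under $p$th powers. So the $p$th power map induces an $\OO_X$-linear map $\FF_0^{\otimes p}\to L^{-1}$, that is, a section of $\OO(pG-L)$. As $P$ is nef, \eqref{G} shows that this section is zero. Hence the saturation $\FF$ of $\FF_0$ in $T_X$ is closed under $p$th powers. Let $\pi:X\to Y$ be the quotient.

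Let $D_t$ be the sum of the components of $D$ to which $\FF$ is not tangent. Then $\FF_0=\FF(-D_t)$, so $c_1(\FF)=D_t-G$. Also $\pi^*\pi(D)=D+(p-1)D_t$. By \eqref{RS},
\[R:=\pi^*(K_Y+\pi(D))\sim K_X+D+(p-1)G,\]
and so $R\cdot P<\frac{2p}{p+1}v$ by \eqref{G}.

If $R$ is big, let $R_+$ be the positive part of its Zariski decomposition. The Hodge index theorem gives
\[\vol(R)=R_+^2\leq\frac{(R_+\cdot P)^2}{P^2}\leq\frac{(R\cdot P)^2}{v}<\frac{4p^2}{(p+1)^2}\,v.\]
If $R$ is not big then $\vol(R)=0$. Since $\deg\pi=p$, in both cases
\[\vol(K_Y+\pi(D))<\frac{4p}{(p+1)^2}\,v.\]

Choose a log resolution $Y_1\to Y$ of $(Y,\pi(D))$ which is an isomorphism outside $\pi(D)\cup\Sing Y$. Let $B_1$ be the reduced preimage of this set. The divisor $K_{Y_1}+B_1$ pushes forward to $K_Y+\pi(D)$, so
\[\vol(Y_1,B_1)\leq\vol(K_Y+\pi(D)).\]
No information about the singularities of $Y$ is needed here.

Finally, $\Sing Y$ is finite, so $(Y_1,B_1)$ is an inseparable model of $(X^{(p)},D^{(p)})$. Twisting by the inverse of the Frobenius automorphism of $k$ gives the required model of $(X,D)$.
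\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{step} for as long as \eqref{large} holds. Each application preserves $\eps$ and multiplies the volume by less than $4p/(p+1)^2\leq8/9$.

If $\eps>0$, the process must therefore stop. If $\eps\leq0$, it stops by Alexeev's theorem that the positive volumes of log surfaces are bounded away from zero, which holds in every characteristic \cite{Alexeev,HK}. When it stops, the required inequality holds.
\end{proof}

\section{Boundedness and cuspidal curves}

We use effective birationality for surfaces in arbitrary characteristic \cite{Alexeev,HK}: there is an integer $m\geq1$ such that $|m(K_X+D)|$ defines a birational map for every log surface of positive volume. The deduction of log birational boundedness from such a statement follows the pattern of \cite{HMX}. We include it for completeness.

\begin{proof}[Proof of Theorem \ref{bounded}]
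By Theorem \ref{main} we may assume that $(X,D)$ has volume $v$ with $0<v\leq c(p+1)^2/p$. Blowing up a point and adding the exceptional curve to the boundary gives an inseparable model of the same volume. So we may assume that there is a birational morphism $\phi:X\to W$ onto a nondegenerate surface in projective space, such that $M=\phi^*\OO(1)$ satisfies $M\leq m(K_X+D)$ up to linear equivalence. In particular $\deg W=M^2\leq m^2v$.

We next bound $M\cdot D$. Run the $(K_X+D)$-program, contracting only extremal curves which are negative for $K+D+4M$. Such a curve $E$ has $E^2<0$, and adjunction gives $(K+D)\cdot E\geq-2$. Hence $M\cdot E=0$, and $\phi$ descends along the contraction. We obtain a decomposition
\[K_X+D+4M=P'+N',\]
with $P'$ nef, $N'$ effective and $P'\cdot N'=M\cdot N'=0$. Since $K_X+D$ is big,
\[4M\cdot(K_X+D+4M)=4M\cdot P'\leq P'^2\leq(4m+1)^2v.\]
Adjunction for an integral member of $|M|$ gives $M\cdot(K_X+M)\geq-2$. Therefore
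\[M\cdot D\leq\tfrac14(4m+1)^2v+2.\]

Thus $W$ and the one-dimensional part $D_W$ of $\phi(D)$ are reduced subschemes of bounded degree in a projective space of bounded dimension. The pairs $(W,D_W)$ are therefore parametrised by a scheme of finite type over $\Fb$. Take log resolutions of the geometric generic fibres, spread them out, and use Noetherian induction. This gives finitely many log smooth families such that each $(W,D_W)$ is resolved by a fibre $(Z,B)$. Here $B$ consists of the exceptional curves of $Z\to W$ and the curves lying over $D_W$.

Finally, resolve the map $X\dashrightarrow Z$ by blowing up points, and add the exceptional curves to the boundary. Each component of the new boundary maps in $W$ to a point or into $D_W$. So its image in $Z$ is a point or a component of $B$.
\end{proof}

We now return to curves. Let $C$ be a component of $D$ of genus $g$, let $n$ be the number of components of $D$, and put $U=X\setminus D$. Omitting Tate twists, the Gysin sequence reads
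\[0\to H^1(X)\to H^1(U)\to\Q_\ell^n\to H^2(X)\to H^2(U)\to H^1(D)^\vee\to H^3(X).\]
Since $b_1(D)\geq2g$, condition \eqref{hom} is equivalent to the following:
\begin{equation}\label{numerical}
\begin{gathered}
b_1(X)=0,\qquad b_2(X)=n,\qquad b_1(D)=2g,\\
\text{and the intersection matrix of $D$ is nonsingular.}
\end{gathered}
\end{equation}
In this case $\eps(X,D)=2g+2$, by \eqref{eps}.

\begin{Lemma}\label{basic}\
\begin{enumerate}
\item[(i)] A curve is homologically cuspidal if and only if its Frobenius twist is.
\item[(ii)] A curve with a cuspidal model is homologically cuspidal.
\item[(iii)] Condition \eqref{hom} passes to inseparable models, with $C$ replaced by one of its Frobenius twists.
\item[(iv)] If \eqref{hom} holds, $g\geq3$ and $C$ is not hyperelliptic, then $\vol(X,D)>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), twist the whole log surface.

For (ii), let $\Gamma$ be the image of a cuspidal model. It is universally homeomorphic to $C$, so $b_1(\PP^2\setminus\Gamma)=0$ and $b_2(\PP^2\setminus\Gamma)=b_1(\Gamma)=2g$. The normalisation of $\Gamma$ is a Frobenius twist of $C$. Now take a log resolution of $(\PP^2,\Gamma)$ and apply (i).

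For (iii), the numbers $b_1$ and $b_2$ of a smooth surface are unchanged by universal homeomorphisms and by deleting finitely many points. The boundary component which dominates $C$ is purely inseparable over $C$.

For (iv), the components of $D$ span the rational N\'eron--Severi group, so $D$ is big. This suffices if $K_X$ is pseudo-effective. Otherwise $X$ is birationally ruled, and it is rational because $b_1(X)=0$. Then $H^0(K_X+C)\cong H^0(K_C)$, so the rational map given by $|K_X+C|$ restricts to the canonical embedding of $C$. A rational surface cannot dominate $C$. Hence the image of this map is a surface, and $K_X+D$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{constructible}]
Take the families of Theorem \ref{bounded} for $c=2g+2$. After a finite \'etale base change, we may assume that every boundary component has geometrically irreducible fibres. In each family the Betti numbers of the surface are then constant, as are the genera and intersection numbers of the boundary components.

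Consider one of the families together with a marked boundary component of genus $g$. Call a geometric fibre $(Z,B)$ \emph{good} if there are a sequence of point blow-ups $X\to Z$ and a divisor $D$ on $X$ with the following properties:
\begin{itemize}
\item $D$ consists of exceptional curves and strict transforms of components of $B$;
\item $D$ contains the strict transform of the marked component;
\item $(X,D)$ satisfies \eqref{numerical}.
\end{itemize}

We claim that if one fibre is good then all are. At each stage of the sequence, the strict transform of $B$ and the exceptional curves form a simple normal crossings divisor. The next centre lies on two, one or none of its components. On any other fibre we may blow up a point lying on exactly the corresponding components. The resulting surface has the same Betti numbers, and the resulting divisor has the same genera and intersection matrix. So \eqref{numerical} holds for it too, which proves the claim.

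Let $Q_g$ be the union of the hyperelliptic locus and the images in $M_{g,\F_p}$ of the marked families with good fibres. There are finitely many such families, and they are defined over a finite field. So $Q_g$ is constructible. A curve whose moduli point lies in $Q_g$ is either hyperelliptic or a Frobenius twist of the marked component of a good fibre. By Lemma \ref{basic}(i) and (ii), it is homologically cuspidal.

Conversely, let $C$ be homologically cuspidal and not hyperelliptic. Apply Theorem \ref{bounded} to a log surface satisfying \eqref{hom}. By Lemma \ref{basic}(iii) and (iv), case (ii) of that theorem occurs. The component of genus $g$ cannot be contracted by a birational morphism of smooth surfaces. Hence a Frobenius twist of $C$ is the marked component of a good fibre. Frobenius twists have the same image in $M_{g,\F_p}$, so the moduli point of $C$ lies in $Q_g$.
\end{proof}

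\begin{thebibliography}{99}

\bibitem{Alexeev} V. Alexeev, Boundedness and $K^2$ for log surfaces, \emph{Internat. J. Math.} 5 (1994), 779--810.

\bibitem{Ekedahl} T. Ekedahl, Foliations and inseparable morphisms, in \emph{Algebraic geometry, Bowdoin 1985}, Proc. Sympos. Pure Math. 46, Part 2, Amer. Math. Soc., 1987, 139--149.

\bibitem{Ferrand} D. Ferrand, Set theoretical complete intersections in characteristic $p>0$, in \emph{Algebraic geometry (Copenhagen, 1978)}, Lecture Notes in Math. 732, Springer, 1979, 82--89.

\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{Gorlach} P. G\"orlach, Injection dimensions of projective varieties, preprint, 2019.

\bibitem{GSZ} Y. Gu, X. Sun and M. Zhou, Slope inequalities and a Miyaoka--Yau type inequality, \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem{HK} C. D. Hacon and S. J. Kov\'acs, On the boundedness of slc surfaces of general type, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 19 (2019).

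\bibitem{HMX} C. D. Hacon, J. McKernan and C. Xu, On the birational automorphisms of varieties of general type, \emph{Ann. of Math.} 177 (2013), 1077--1111.

\bibitem{Katz} N. M. Katz, Nilpotent connections and the monodromy theorem, \emph{Publ. Math. IH\'ES} 39 (1970), 175--232.

\bibitem{KNS} R. Kobayashi, S. Nakamura and F. Sakai, A numerical characterization of ball quotients for normal surfaces with branch loci, \emph{Proc. Japan Acad. Ser. A} 65 (1989), 238--241.

\bibitem{Kollar} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem{LangerSS} A. Langer, Semistable sheaves in positive characteristic, \emph{Ann. of Math.} 159 (2004), 251--276.

\bibitem{LangerLog} A. Langer, The Bogomolov--Miyaoka--Yau inequality for logarithmic surfaces in positive characteristic, \emph{Duke Math. J.} 165 (2016), 2737--2769.

\bibitem{Lipman} J. Lipman, Rational singularities, with applications to algebraic surfaces and unique factorization, \emph{Publ. Math. IH\'ES} 36 (1969), 195--279.

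\bibitem{Miyaoka} Y. Miyaoka, The maximal number of quotient singularities on surfaces with given numerical invariants, \emph{Math. Ann.} 268 (1984), 159--171.

\bibitem{Piene} R. Piene, Cuspidal projections of space curves, \emph{Math. Ann.} 256 (1981), 95--119.

\bibitem{RS} A. N. Rudakov and I. R. Shafarevich, Inseparable morphisms of algebraic surfaces, \emph{Math. USSR-Izv.} 10 (1976), 1205--1237.

\bibitem{SB} N. I. Shepherd-Barron, Unstable vector bundles and linear systems on surfaces in characteristic $p$, \emph{Invent. Math.} 106 (1991), 243--262.

\bibitem{Szpiro} L. Szpiro, Sur le th\'eor\`eme de rigidit\'e de Parsin et Arakelov, \emph{Ast\'erisque} 64 (1979), 169--202.

\bibitem{Tanaka} H. Tanaka, Minimal model program for excellent surfaces, \emph{Ann. Inst. Fourier} 68 (2018), 345--376.

\bibitem{Tono} K. Tono, On the number of the cusps of cuspidal plane curves, \emph{Math. Nachr.} 278 (2005), 216--221.

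\bibitem{Yin} Q. Yin, The generic nontriviality of the Faber--Pandharipande cycle, \emph{Int. Math. Res. Not.} (2015), no.~5, 1263--1277.

\end{thebibliography}

\end{document}
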